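# Invariant surfaces of higher genus for hyperbolic toral automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smale asked whether a hyperbolic toral automorphism can have a compact invariant set that is a manifold of positive dimension but not a finite union of translated subtori. We show that it can. An explicit automorphism of $\mathbb T^4$ preserves a locally flat closed surface of genus two, and four is the least possible ambient dimension. Every genus $g\ge2$ occurs in $\mathbb T^4$, with a totally irreducible automorphism and with any Hölder exponent less than one. In higher dimensions there are invariant closed manifolds that are not aspherical.

## 1. Introduction

An automorphism $A\in GL(d,\mathbb Z)$ of $\mathbb T^d$ is *hyperbolic* if it has no eigenvalue of modulus one. A set $V$ is *invariant* if $A(V)=V$. The following question is due to Smale. Its study goes back to Hirsch's 1970 paper [Hi], and we use the formulation in [Ba].

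> Can a hyperbolic toral automorphism have a compact invariant subset homeomorphic to a closed manifold of positive dimension, other than a finite union of translated subtori?

### Previous results

With enough regularity there is rigidity. Franks [Fr2] showed that a compact invariant set containing a $C^2$ arc contains a coset of a subtorus. Mañé [Ma] showed that the orbit closure of any nonconstant rectifiable path contains a coset of a nontrivial subtorus invariant under a power of $A$. Without the manifold condition there is flexibility: Hancock [Ha] and Przytycki [Pr] constructed invariant sets of intermediate topological dimensions.

The closest approaches to an example come from mapping pseudo-Anosov homeomorphisms into toral automorphisms by Franks' semiconjugacy [Fr1].

- Fathi [Fa] obtained invariant sets that are finite-to-one images of closed surfaces, under maps that are locally injective away from the singularities.
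- Barge and Kwapisz [BK] proved that the map is almost everywhere one-to-one if the foliations are orientable and the action on first homology is hyperbolic.
- Band [Ba] proved, for a class of pseudo-Anosov maps, that the map is never locally injective at the singularities.

To my knowledge, no embedded example was known.

### New results

A surface in a $4$-manifold is *locally flat* if the pair is locally homeomorphic to $(\mathbb R^4,\mathbb R^2)$. Surfaces in the following statements are closed, connected and orientable.

**Theorem A.** *The hyperbolic automorphism*
$$\begin{pmatrix}1&6\\18&109\end{pmatrix}\oplus\begin{pmatrix}1&18\\6&109\end{pmatrix}$$
*of $\mathbb T^4$ has an invariant locally flat surface of genus two. For a hyperbolic automorphism of $\mathbb T^d$ with $d\le3$, the only invariant closed manifold of positive dimension is $\mathbb T^d$.*

Call $A$ *totally irreducible* if every positive power of $A$ has irreducible characteristic polynomial over $\mathbb Q$.

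**Theorem B.** *For every $g\ge2$ and $0<\alpha<1$, some totally irreducible hyperbolic automorphism of $\mathbb T^4$ has an invariant locally flat surface of genus $g$. This surface is the image of a polyhedral surface under a homeomorphism $h$ of $\mathbb T^4$ such that $h$ and $h^{-1}$ are $\alpha$-Hölder.*

By Mañé's theorem, $\alpha=1$ is impossible.

**Theorem C.** *For every hyperbolic $M\in GL(2,\mathbb Z)$, some positive power of $M\oplus M$ has an invariant locally flat surface of genus at least two.*

**Theorem D.** *For every $r\ge3$, some hyperbolic automorphism of $\mathbb T^{6r}$ has an invariant set homeomorphic to a closed connected $(2r-2)$-manifold whose fundamental group has no classifying space with finite $r$-skeleton. In particular, this manifold is not aspherical.*

The restriction of a hyperbolic automorphism to a compact invariant set is expansive. Hiraide [Hr] and Lewowicz [Le] proved that an expansive homeomorphism of a closed surface is conjugate to an Anosov or pseudo-Anosov map, and that the sphere has none. So the dynamics on our surfaces is pseudo-Anosov. Moreover, Theorem B completes the list in the orientable case: *a closed connected orientable surface is an invariant set of some hyperbolic toral automorphism if and only if it is not the sphere.*

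### Method

Our straightening step resembles the coarse hyperbolicity principle behind Frankel's closed orbit theorem for quasigeodesic flows [F, §8]. Frankel starts with a flow that is not assumed to be hyperbolic. Two endpoint maps straighten its orbits to orbits of an ambient algebraic Anosov system, the geodesic flow. The straightening moves points a bounded distance, so the original flow inherits hyperbolicity up to a bounded error. That error is carried by the compact sets on which both endpoint maps are constant.

Frankel uses this principle to transfer information from the algebraic system to the topological one. We transfer it in the opposite direction. We first build a homeomorphism of $\mathbb T^4$ that visibly preserves a polyhedral surface. We then straighten it, and show by a three-term inequality that the bounded error sets are single points. The straightening therefore carries the surface, intact, into the algebraic system.

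On a torus the straightening map is Franks' semiconjugacy [Fr1]. On the surface, our homeomorphisms are modelled on Thurston's products of multitwists [Th]. Surfaces in products of graphs are familiar in geometric topology; see [KKS]. The construction in §§2–5 is self-contained.

## 2. Straightening

**Lemma 1** (cf. [Fr1]). *Let $\Gamma\subset\mathbb R^d$ be a lattice, and let $L$ be a hyperbolic linear map with $L\Gamma=\Gamma$. Let $\Phi$ be a homeomorphism of $\mathbb R^d$ with $\Phi(p+\gamma)=\Phi(p)+L\gamma$ for $\gamma\in\Gamma$. Then there is a continuous $h:\mathbb R^d\to\mathbb R^d$ such that $h-\mathrm{id}$ is $\Gamma$-periodic and $h\Phi=Lh$. Moreover,*
$$h(p)=h(p')\quad\Longrightarrow\quad \sup_{k\in\mathbb Z}|\Phi^kp-\Phi^kp'|<\infty .$$

*Proof.* Let $\pi^u,\pi^s$ be the projections for the hyperbolic splitting $E^u\oplus E^s$ of $L$. The map $\beta=\Phi-L$ is periodic, hence bounded. Define the endpoint maps
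$$
\begin{aligned}
e^+&=\lim_{k\to\infty}L^{-k}\pi^u\Phi^k=\pi^u+\sum_{k\ge0}L^{-k-1}\pi^u\,\beta\circ\Phi^k,\\
e^-&=\lim_{k\to\infty}L^{k}\pi^s\Phi^{-k}=\pi^s-\sum_{k\ge0}L^{k}\pi^s\,\beta\circ\Phi^{-k-1}.
\end{aligned}\tag{1}
$$
The series arise by telescoping. They converge uniformly, and their terms are periodic. The limit formulas give $e^\pm\Phi=Le^\pm$. Put $h=e^++e^-$.

If $h(p)=h(p')$, then $h(\Phi^kp)=h(\Phi^kp')$ for all $k$. Hence $|\Phi^kp-\Phi^kp'|\le2\sup|h-\mathrm{id}|$. ∎

## 3. A polyhedral surface in the four-torus

Let $\omega=e^{2\pi i/3}$. Indices of directions are taken modulo $3$. Put
$$v_j=\omega^{j+1}-\omega^{j+2}=i\sqrt3\,\omega^j,\qquad \Lambda=i\sqrt3\,\mathbb Z[\omega],\qquad T=\mathbb C^2/\Lambda^2,$$
where $\Lambda^2=\Lambda\times\Lambda$. We give $\mathbb C^2$ the norm $|x|+|y|$. Any two of the $v_j$ form a basis of $\Lambda$. The lattice $\Lambda$ has index $3$ in $\mathbb Z[\omega]$, and $\omega^j\equiv1 \pmod\Lambda$.

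Tile $\mathbb C$ by unit equilateral triangles with vertex set $\mathbb Z[\omega]$. Each triangle has one vertex in each of $\Lambda$, $1+\Lambda$ and $-1+\Lambda$. The edges joining the first two classes are
$$e(m,j)=[m,\,m+\omega^j],\qquad m\in\Lambda .$$
We say that $e(m,j)$ has *direction* $j$. The union $Y$ of these edges is the honeycomb graph. It is connected, and each of its vertices meets one edge of each direction. The quotient $Y/\Lambda$ consists of two vertices joined by three edges.

Define
$$P=\bigcup_{l,m\in\Lambda,\ k\ne j}e(l,k)\times e(m,j)\subset\mathbb C^2,\qquad \Sigma=P/\Lambda^2\subset T.$$

**Lemma 2.** *$P$ is connected, and $\Sigma$ is a locally flat closed orientable surface of genus two.*

*Proof.* The square complex $P$ contains the whole $1$-skeleton of $Y\times Y$, so it is connected.

Take a vertex $(x_0,y_0)$. The edges of $Y$ leave $x_0$ along the vectors $\varepsilon\omega^k$ and leave $y_0$ along the vectors $\varepsilon'\omega^j$, for fixed signs $\varepsilon,\varepsilon'$. After translation, the open star of $(x_0,y_0)$ in $P$ is an open subset of the cone
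$$\{(\varepsilon u\omega^k,\ \varepsilon' t\omega^j): u,t\ge0,\ k\neq j\}.$$
The linear map $(x,y)\mapsto\varepsilon x-\varepsilon'y$ sends the six quadrants of this cone to the sectors spanned by $\omega^k$ and $-\omega^j$, $k\ne j$. These are six sectors of angle $\pi/3$ that tile $\mathbb C$, so the cone projects homeomorphically onto $\mathbb C$. In suitable linear coordinates it is therefore the graph of a continuous map $\mathbb R^2\to\mathbb R^2$. The open stars cover $P$, so $P$ is a locally flat surface.

The complex $\Sigma$ has $4$ vertices, $12$ edges and $6$ squares, so $\chi(\Sigma)=-2$. Parametrize the square with directions $(k,j)$ by $(u\omega^k,t\omega^j)$, $0\le u,t\le1$. Set
$$\epsilon_{kj}=1\ \text{ if } j=k+1,\qquad \epsilon_{kj}=-1\ \text{ if } j=k-1.$$
Two squares that share an edge have opposite signs, and are glued along the same side of the parameter square by the identity. So the forms $\epsilon_{kj}\,du\wedge dt$ orient $\Sigma$. ∎

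## 4. Homeomorphisms preserving the surface

If $y$ is interior to an edge of direction $j$, the fibre of $P$ over $y$ consists of the zigzag lines in $Y$ that avoid direction $j$. We will slide points along these zigzags. The main task is to extend this sliding to $\mathbb C^2$ with good Lipschitz bounds.

### 4.1 Auxiliary functions

Let $R(m,j)$ be the rhombus formed by the two triangles containing $e(m,j)$. These rhombi tile $\mathbb C$. Let $\rho(y)$ be the distance from $y$ to the union of their boundaries. Then
$$\rho(m+t\omega^j)=\tfrac{\sqrt3}{2}\min(t,1-t)\qquad(m\in\Lambda,\ 0\le t\le1).\tag{2}$$

Let $s:\mathbb C\to[0,1]$ be affine on each triangle, with values $0,1,\frac12$ on $\Lambda$, $1+\Lambda$, $-1+\Lambda$ respectively. On $R(m,j)$ we have $s(y)=\operatorname{Re}((y-m)\omega^{-j})$. Thus $s$ is $\Lambda$-periodic and $1$-Lipschitz.

The functions
$$c_j(y)=\tfrac13\big(2\operatorname{Re}(y\omega^{-j})+s(y)\big)$$
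are $1$-Lipschitz. Direct substitution gives
$$\sum_jc_j(y)\omega^j=y,\qquad c_j(t\omega^k)=t\,\delta_{jk}\quad(0\le t\le1),\qquad c_j(\Lambda)\subset\mathbb Z.$$

For $a=(a_0,a_1,a_2)\in\mathbb Z^3$, put
$$n=\max_j|a_j|,\qquad \eta=\sum_j(n-|a_j|).$$
Call $a$ *admissible* if its entries have the same sign and $n-3\eta\ge6$. For Theorem A only $a=\pm(6,6,6)$ is needed.

Fix an admissible $a$, and define
$$N_a(y)=\sum_ja_jc_j(y)v_j,\qquad J_ay=\tfrac23\sum_ja_j\operatorname{Re}(y\omega^{-j})\,v_j .$$
The map $J_a$ is real linear, $J_a\Lambda\subset\Lambda$, and $N_a-J_a$ is $\Lambda$-periodic. If $a=(n,n,n)$, both maps are simply multiplication by $i\sqrt3\,n$. In general,
$$N_a(m+t\omega^j)=J_am+ta_jv_j\qquad(m\in\Lambda,\ 0\le t\le1).\tag{3}$$
Since $\pm N_a(y)=i\sqrt3\,ny-\sum_j(n-|a_j|)c_j(y)v_j$, we also have
$$\sqrt3\,(n-\eta)\,|y-y'|\le|N_a(y)-N_a(y')|\le3\sqrt3\,n\,|y-y'|.\tag{4}$$

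For $u\in\mathbb R$ and $\delta\ge0$, write $[u]_\delta=\max(-\delta,\min(u,\delta))$. Put $\delta(y)=4n\rho(y)/\sqrt3$. For $x,X\in\mathbb C$ and $y\in R(m,j)$, define
$$K_a(x,X,y)=-\tfrac12\,[\,s(X)-s(x)\,]_{\delta(y)}\;\omega^j .$$
This vanishes when $y$ is on the boundary of a rhombus, so it is well defined. It is $\Lambda$-periodic in each variable, and $\frac12$-Lipschitz in each of $x$ and $X$.

In the variable $y$, it is $(2n/\sqrt3)$-Lipschitz on each rhombus. Subdividing segments gives the same bound on all of $\mathbb C$. Writing $\Delta$ for the difference between two values, we obtain
$$|\Delta K_a|\le\tfrac12|\Delta x|+\tfrac12|\Delta X|+\tfrac{2n}{\sqrt3}|\Delta y|.\tag{5}$$

### 4.2 The homeomorphisms

Consider the equation
$$X-x=N_a(y)+K_a(x,X,y).\tag{6}$$
By (5) and the contraction principle, it has a unique solution $X$ for each $(x,y)$. Define
$$F_a(x,y)=(y,X),\qquad L_a(x,y)=(y,\ x+J_ay).$$
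Note that $L_a$ maps $\Lambda^2$ bijectively to itself.

**Proposition 3.** *Let $a$ be admissible.*

1. *$F_a$ is a homeomorphism of $\mathbb C^2$, and both $F_a$ and $F_a^{-1}$ are $14n$-Lipschitz.*
2. *$F_a(p+\gamma)=F_a(p)+L_a\gamma$ for $\gamma\in\Lambda^2$.*
3. *$F_a(P)=P$.*
4. *Any two solutions of (6) satisfy*
$$|\Delta x|+|\Delta X|\ge\kappa(a)\,|\Delta y|,\qquad\text{where }\ \kappa(a)=\frac{2(n-3\eta)}{3\sqrt3}\ge\frac4{\sqrt3}>2 .$$

*Proof.* (1) Exchanging $x$ and $X$ turns equation (6) for $a$ into equation (6) for $-a$. So $F_a$ is bijective, with
$$F_a^{-1}=\sigma F_{-a}\sigma,\qquad \sigma(x,y)=(y,x).$$
Subtract two instances of (6) and use (4) and (5). This gives $|\Delta X|\le3|\Delta x|+13n|\Delta y|$, and the Lipschitz bounds follow.

(2) If $(x,X,y)$ solves (6) and $l,m\in\Lambda$, then so does $(x+l,\ X+l+J_am,\ y+m)$.

(3) Let $(x,y)\in P$. Write $y=m+t\omega^j$ with $m\in\Lambda$ and $0\le t\le1$, where $x$ lies on an edge of direction different from $j$.

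The edges of directions $j+1$ and $j+2$ form disjoint bi-infinite zigzags. Parametrize the one through $x$ by arc length as $\zeta:\mathbb R\to Y$, with $\zeta(0)=x$. Choose the orientation so that the velocity alternates between
$$\omega^{j+1}=\tfrac12(v_j-\omega^j)\qquad\text{and}\qquad-\omega^{j+2}=\tfrac12(v_j+\omega^j).$$
The derivative of $s\circ\zeta$ is $+1$ in the first case and $-1$ in the second. Integrating gives
$$\zeta(\tau)-x=\tfrac\tau2\,v_j-\tfrac12\big(s(\zeta(\tau))-s(x)\big)\,\omega^j.$$
Put $X=\zeta(2a_jt)+J_am$. By (3) and the periodicity of $s$,
$$X-x=N_a(y)-\tfrac12\big(s(X)-s(x)\big)\omega^j.$$
The function $s\circ\zeta$ is $1$-Lipschitz and $2$-periodic, so it equals $s(x)$ at both $0$ and $2a_j$. Using (2), we get
$$|s(X)-s(x)|\le2|a_j|\min(t,1-t)\le\delta(y).$$
So the truncation in $K_a$ has no effect, and $X$ is the solution of (6).

The point $X$ lies on an edge of direction different from $j$, so $(y,X)\in P$. This proves $F_a(P)\subset P$. Equality follows from $F_a^{-1}=\sigma F_{-a}\sigma$ and $\sigma(P)=P$.

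(4) By (4), (5) and (6),
$$\sqrt3\,(n-\eta)|\Delta y|\le|\Delta N_a|\le\tfrac32\big(|\Delta x|+|\Delta X|\big)+\tfrac{2n}{\sqrt3}|\Delta y|.$$
Since $\sqrt3(n-\eta)-2n/\sqrt3=(n-3\eta)/\sqrt3$, this is the claim. ∎

## 5. The straightening is a homeomorphism

Let $a,b$ be admissible triples with positive entries. Put $\Phi=F_{-b}\circ F_a$ and $L=L_{-b}L_a$. Explicitly,
$$L(x,y)=\big(x+J_ay,\ \ y-J_b(x+J_ay)\big).\tag{7}$$

**Theorem 4.** *$L$ is hyperbolic. There is a homeomorphism $h$ of $\mathbb C^2$, commuting with translations by $\Lambda^2$, such that $h\Phi=Lh$. Consequently $h(\Sigma)\subset T$ is an $L$-invariant locally flat surface of genus two.*

*Proof.* Let $\kappa=\min(\kappa(a),\kappa(b))>2$. We use the following observation twice. A bounded nonnegative sequence $(d_k)_{k\in\mathbb Z}$ satisfying
$$\kappa\, d_k\le d_{k-1}+d_{k+1}\qquad\text{for all }k\tag{8}$$
is identically zero, because its supremum $D$ satisfies $\kappa D\le2D$.

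*Hyperbolicity.* Since $N_a-J_a$ is bounded, rescaling (4) gives $|J_ay|\ge\sqrt3(n-\eta)|y|\ge\kappa|y|$. Likewise $|J_by|\ge\kappa|y|$.

Write an orbit of $L$ as $L^kp=(z_{2k},z_{2k+1})$. Then $z_{k+1}-z_{k-1}$ equals $J_az_k$ or $-J_bz_k$, according to the parity of $k$. So $d_k=|z_k|$ satisfies (8), and $L$ has no nonzero bounded orbit. An eigenvalue of modulus one would produce such an orbit. Hence $L$ is hyperbolic.

*Injectivity.* By Proposition 3(1) and (2), Lemma 1 applies and gives a map $h$. For $p,p'\in\mathbb C^2$, write
$$\Phi^kp=(z_{2k},z_{2k+1}),\qquad\Phi^kp'=(z'_{2k},z'_{2k+1}),\qquad d_k=|z_k-z'_k|.\tag{9}$$
For each $k$, the pair $(z_k,z_{k+1})$ is the image of $(z_{k-1},z_k)$ under $F_a$ or $F_{-b}$. The primed pairs are related by the same map. So (8) holds by Proposition 3(4).

If $h(p)=h(p')$, then $(d_k)$ is bounded by Lemma 1. It therefore vanishes, and $p=p'$.

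*Conclusion.* Since $h$ is injective and commutes with $\Lambda^2$, it descends to a continuous injection $T\to T$. This is a homeomorphism by invariance of domain and compactness, and so is its lift $h$. Finally, $L(h(P))=h(\Phi(P))=h(P)$, and Lemma 2 finishes the proof. ∎

**Finite covers.** Let $\Gamma\subset\Lambda^2$ have finite index $q$. Since $P$ is connected, $h(P)/\Gamma$ is a connected $q$-fold cover of $h(\Sigma)$. It is thus a locally flat orientable surface of genus $q+1$ in the four-torus $\mathbb C^2/\Gamma$. It is invariant under every power of $L$ that preserves $\Gamma$. Some positive power does so, because there are only finitely many sublattices of index $q$.

## 6. Proofs of Theorems A, B and C

### Proof of Theorem A

Take constant triples, and write $a,b\ge6$ for their values. Let $J$ be multiplication by $i\sqrt3$, so that $J^2=-3$ and $Jv_j=v_{j+1}-v_{j+2}$. The vectors
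$$(Jv_0,0),\quad(0,v_0),\quad(v_1,0),\quad(0,-Jv_1)$$
form a basis of $\Lambda^2$. By (7), in this basis
$$L=\begin{pmatrix}1&a\\3b&1+3ab\end{pmatrix}\oplus\begin{pmatrix}1&3a\\b&1+3ab\end{pmatrix}.\tag{10}$$
Theorem 4 with $a=b=6$ proves the first assertion.

The second assertion is classical, but we include a proof. Let $V\subset\mathbb T^d$, $d\le3$, be a closed manifold of positive dimension, invariant under a hyperbolic automorphism $A$. Passing to a component and a power, we may assume that $V$ is connected. If $\dim V=d$, then $V=\mathbb T^d$. The circle has no expansive homeomorphism. It remains to exclude a surface in $\mathbb T^3$.

Replacing $A$ by $A^{-1}$ if necessary, assume $\dim E^s=1$. By the Hiraide–Lewowicz theorem, $V$ contains a nontrivial arc whose forward iterates have diameters tending to zero. Such an arc is a segment parallel to $E^s$. Iterating backwards, we find arbitrarily long such segments in $V$.

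The characteristic polynomial of $A$ is a cubic with constant term $\pm1$ and no root $\pm1$, so it is irreducible. Hence the linear flow along $E^s$ is minimal. This forces $V=\mathbb T^3$, a contradiction. ∎

### Proof of Theorem B

Take $a=(n,n,n)$ and $b=(n-1,n,n+1)$ with $n\ge14$. Both are admissible, and
$$\frac\kappa2=\frac{n-8}{3\sqrt3}\ge\frac n{13}.$$

*Eigenvalues.* From the definition,
$$J_by=\tfrac{i}{\sqrt3}\big(3ny+(\omega-1)\bar y\big),\qquad\text{so}\qquad -J_aJ_by=3n^2y+n(\omega-1)\bar y .$$
Since $|\omega-1|=\sqrt3$, the real linear map $-J_aJ_b$ has eigenvalues $\theta_\pm=3n^2\pm\sqrt3\,n$.

Let $u$ be an eigenvector with eigenvalue $\theta$. By (7), $L$ acts on the real span of $(u,0)$ and $(0,-J_bu)$ by the matrix $\left(\begin{smallmatrix}1&\theta\\1&1+\theta\end{smallmatrix}\right)$. Hence $L$ has four distinct positive eigenvalues, the solutions of
$$\lambda+\lambda^{-1}=2+3n^2\pm\sqrt3\,n.$$
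The two expanding eigenvalues lie in $(n^2,4n^2)$.

*Irreducibility.* Each eigenvalue $\lambda$ is an algebraic unit with $\sqrt3\in\mathbb Q(\lambda)$, so it has degree $2$ or $4$. If the degree were $2$, its conjugate would be positive and hence equal to $\lambda^{-1}$. Then $\lambda+\lambda^{-1}$ would be rational, which it is not.

So the four eigenvalues are Galois conjugate. For each $k\ge1$, their $k$th powers are distinct and Galois conjugate. Thus $L$ is totally irreducible.

*Regularity.* Choose $n$ so large that
$$(15n)^\alpha<n\qquad\text{and}\qquad 13/n\le(2n)^{-\alpha}.$$
Constants below may depend on $n$ and $\alpha$.

By Proposition 3(1), $\Phi^{\pm1}$ are $(15n)^2$-Lipschitz. The map $\beta=\Phi-L$ is bounded and Lipschitz, hence $\alpha$-Hölder. So the $k$th term of each series in (1) has $\alpha$-Hölder seminorm at most $Cn^{-2k}(15n)^{2k\alpha}$. These bounds are summable, so $h$ is $\alpha$-Hölder on the torus.

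For the inverse, suppose $0<\varepsilon=|h(p)-h(p')|\le1$. Let $m\ge0$ be the largest integer with $(2n)^{2m}\varepsilon\le1$. For $|k|\le m$,
$$|h(\Phi^kp)-h(\Phi^kp')|=|L^k(h(p)-h(p'))|\le C.$$
Since $h-\mathrm{id}$ is bounded, the numbers in (9) satisfy $d_k\le C'$ for $-2m\le k\le2m+1$. By (8), $d_k\le(13/n)\max(d_{k-1},d_{k+1})$. Applying this $2m$ times gives
$$|p-p'|=d_0+d_1\le2C'(13/n)^{2m}\le2C'(2n)^{-2m\alpha}\le C''\varepsilon^\alpha.$$
So $h^{-1}$ is $\alpha$-Hölder on the torus.

*Genus.* Pass to a sublattice of index $g-1$ and a power of $L$ preserving it, as at the end of §5. Total irreducibility and the Hölder estimates persist. ∎

### Proof of Theorem C

Choose an even $k>0$ with $M^k\equiv I\pmod{108}$. Then $M^k$ has determinant $1$ and trace $t=2+108c$ for some integer $c\ge1$. Take $a=6$ and $b=6c$ in (10).

Both $L$ and $A=M^k\oplus M^k$ are annihilated by the irreducible polynomial $X^2-tX+1$. So they are conjugate over $\mathbb Q$, and there is a nonsingular integer matrix $Q$ with $QA=LQ$.

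The preimage of $h(\Sigma)$ under the covering $Q:\mathbb T^4\to T$ is $A$-invariant. By the end of §5, it is a connected locally flat orientable surface of genus $1+|\det Q|$. ∎

## 7. Invariant manifolds that are not aspherical

Take $a=b=(6,6,6)$, with $\Phi$, $L$ and $h$ as in Theorem 4, now regarded as maps of $T$. Put
$$W=(\mathbb R/2\mathbb Z)^2,\qquad B=\begin{pmatrix}1&-12\\-12&145\end{pmatrix}.$$

**Proposition 5.** *The hyperbolic automorphism $L\times B$ of $T\times W\cong\mathbb T^6$ has an invariant set $S$ homeomorphic to the closed orientable surface of genus five. The projection $f:S\to W$ is a threefold branched cover, totally ramified over the four $2$-torsion points and unramified elsewhere.*

*Proof.* In the coordinates of Lemma 2, define $\varpi:\Sigma\to W/\{\pm1\}$ by
$$\varpi(u\omega^k,t\omega^j)=\pm(u,\epsilon_{kj}t).$$
This is consistent along edges, because $\pm(u,t)=\pm(u,-t)$ whenever $u$ or $t$ is an integer.

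The space $W/\{\pm1\}$ is a sphere made of two unit squares. Three squares of $\Sigma$ map to each of them, and adjacent squares map to different ones. So $\varpi$ is a threefold covering away from the four corners. Each corner has a single preimage, so the monodromy around it is a $3$-cycle.

Let
$$S_0=\{(p,w)\in\Sigma\times W:\ \varpi(p)=\pm w\}.$$
The projection $S_0\to W$ is a threefold covering away from the $2$-torsion points. Around each such point, the monodromy is the square of a $3$-cycle, hence a $3$-cycle, and the fibre over the point is a singleton. The compact space $S_0$ is therefore the associated connected branched cover. It is orientable with Euler characteristic $-8$, so it has genus five.

It remains to check invariance. Let $y=m+t\omega^j$. Parametrize a zigzag avoiding direction $j$ as in Proposition 3, but now with $\zeta(0)\in\Lambda$. Then
$$\varpi(\zeta(\xi),y)=\pm(\xi,-t).$$
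For a constant triple with value $\nu$, the sliding replaces $\xi$ by $\xi+2\nu t$. The swap $\sigma$ induces $\pm(w_1,w_2)\mapsto\pm(w_2,-w_1)$. Hence $F_{(\nu,\nu,\nu)}$ induces
$$\pm(w_1,w_2)\mapsto\pm(w_2,\,-w_1+2\nu w_2).$$
Applying first $\nu=6$ and then $\nu=-6$ gives $\varpi\Phi=B\varpi$ on $\Sigma$. Thus $S_0$ is invariant under $\Phi\times B$, and we take $S=(h\times\mathrm{id})(S_0)$. ∎

The map on $S$ is a branched lift of $B$, so its invariant foliations are orientable. Embedded examples therefore also exist among pseudo-Anosov maps with orientable foliations.

A group has *type $\mathcal F_r$* if it has a classifying space with finite $r$-skeleton. We use the following theorem of Llosa Isenrich [LI, Theorem 1.1], which extends a construction of Dimca, Papadima and Suciu [DPS].

> Let $r\ge3$, and let $f_i:S_i\to E$, $1\le i\le r$, be branched covers of an elliptic curve by closed Riemann surfaces of genus at least two. Suppose that $\sum f_i:\prod S_i\to E$ is surjective on fundamental groups. Then its generic fibre is connected, and has fundamental group of type $\mathcal F_{r-1}$ but not of type $\mathcal F_r$.

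### Proof of Theorem D

Regard $W$ as an elliptic curve, and give $S$ the complex structure for which $f$ is holomorphic. The image of $\pi_1S$ in $\pi_1W$ has finite index. The index is one: $f$ has a fibre consisting of a single point, so it cannot factor through a nontrivial unbranched cover.

Consider
$$G:S^r\to W,\qquad G(q_1,\dots,q_r)=f(q_1)+\dots+f(q_r).$$
A point is critical exactly when every $q_i$ is a ramification point. So every critical value is $2$-torsion. By Ehresmann's theorem, all regular fibres are diffeomorphic to the generic fibre.

The point $w_0=(2/3,0)$ has order three, so it is a regular value. It is fixed by $B$, because $B\equiv I\pmod3$. Therefore
$$V=G^{-1}(w_0)\subset(T\times W)^r\cong\mathbb T^{6r}$$
is a closed $(2r-2)$-manifold, invariant under the product of $r$ copies of $L\times B$.

By the quoted theorem, $V$ is connected and $\pi_1V$ is not of type $\mathcal F_r$. Since $V$ has the homotopy type of a finite complex, it is not aspherical. ∎

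## 8. Remaining cases

Multiplying the example of Theorem A by a hyperbolic automorphism of $\mathbb T^{d-4}$ gives a non-toral invariant submanifold of codimension two in $\mathbb T^d$ for every $d\ge6$. So Smale's question has a negative answer for $d\le3$, and a positive answer for $d=4$ and all $d\ge6$. We do not decide the case $d=5$. We also do not decide whether non-orientable surfaces, or $3$-manifolds other than the torus, can occur.

## References

[Ba] G. Band, *Identifying points of a pseudo-Anosov homeomorphism*, Fund. Math. 180 (2003).

[BK] M. Barge and J. Kwapisz, *Hyperbolic pseudo-Anosov maps almost everywhere embed into a toral automorphism*, Ergodic Theory Dynam. Systems 30 (2010).

[DPS] A. Dimca, Ş. Papadima and A. Suciu, *Non-finiteness properties of fundamental groups of smooth projective varieties*, J. Reine Angew. Math. 629 (2009).

[Fa] A. Fathi, *Some compact invariant sets for hyperbolic linear automorphisms of torii*, Ergodic Theory Dynam. Systems 8 (1988).

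[F] S. Frankel, *Coarse hyperbolicity and closed orbits for quasigeodesic flows*, Ann. of Math. 188 (2018); arXiv:1507.04320.

[Fr1] J. Franks, *Anosov diffeomorphisms*, in Global Analysis, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970.

[Fr2] J. Franks, *Invariant sets of hyperbolic toral automorphisms*, Amer. J. Math. 99 (1977).

[Ha] S. G. Hancock, *Construction of invariant sets for Anosov diffeomorphisms*, J. London Math. Soc. (2) 18 (1978).

[Hr] K. Hiraide, *Expansive homeomorphisms of compact surfaces are pseudo-Anosov*, Osaka J. Math. 27 (1990).

[Hi] M. W. Hirsch, *On invariant subsets of hyperbolic sets*, in Essays on Topology and Related Topics, Springer, 1970.

[KKS] A. Koyama, J. Krasinkiewicz and S. Spież, *Generalized manifolds in products of curves*, Trans. Amer. Math. Soc. 363 (2011).

[Le] J. Lewowicz, *Expansive homeomorphisms of surfaces*, Bol. Soc. Brasil. Mat. 20 (1989).

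[LI] C. Llosa Isenrich, *Branched covers of elliptic curves and Kähler groups with exotic finiteness properties*, Ann. Inst. Fourier 69 (2019); arXiv:1606.03142.

[Ma] R. Mañé, *Orbits of paths under hyperbolic toral automorphisms*, Proc. Amer. Math. Soc. 73 (1979).

[Pr] F. Przytycki, *Construction of invariant sets for Anosov diffeomorphisms and hyperbolic attractors*, Studia Math. 68 (1980).

[Th] W. P. Thurston, *On the geometry and dynamics of diffeomorphisms of surfaces*, Bull. Amer. Math. Soc. 19 (1988).
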